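\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Anderson Localization with Non-Summable Hopping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
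\maketitle

\begin{abstract}
We study the Anderson model on $\Z^d$ with Cauchy disorder and hopping amplitude $|x-y|^{-\alpha}$, $0<\alpha\le d$, in which every site has infinitely many resonant partners. For $\alpha=d$ and strong disorder, the spectrum is shown to be pure point at all energies, which confirms a prediction of Burin and Maksimov for this disorder law. For $\alpha<d$, we obtain pure point spectrum on a half-line of energies, together with a spreading bound governed by the dual exponent $2d-\alpha$. The half-line exhausts $\R$ as $\alpha$ tends to $d$ and the disorder grows.
\end{abstract}

\tableofcontents

\section{Introduction}

A random potential can trap a quantum particle which hops between the sites of a lattice. This was discovered by Anderson \cite{And}, who was interested in spin diffusion and allowed hops of any length. His argument requires the hopping amplitude in three dimensions to fall off faster than $|x|^{-3}$. The borderline decay is that of dipolar couplings, and Levitov \cite{Lev} argued that these delocalize excitations however strong the disorder is. See \cite{DASS} for numerical support in a related model.

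Consider the operator
\[
(H\psi)(x)=\eps\sum_{y\neq x}K(x-y)\psi(y)+V_x\psi(x)
\]
on $\ell^2(\Z^d)$, with independent and identically distributed $V_x$. Small $\eps$ means strong disorder. Two sites are called \emph{resonant} if $|V_x-V_y|<\eps|K(x-y)|$, and the mean number of partners of a site is comparable to $\eps\sum_x|K(x)|$. For $K(x)=|x|^{-\alpha}$ this number is infinite exactly when $\alpha\le d$. This count is the basis of the common rule that localization requires $\alpha>d$.

Burin and Maksimov \cite{BM} predicted in 1989 that the isotropic amplitude $|x|^{-3}$ on a three-dimensional lattice is an exception, and that localized states survive. Their prediction has been supported numerically in \cite{CXK}. The authors of \cite{DKSS} observed localization for $\alpha<d=1$, with the same decay as for the exponent $2d-\alpha$. A non-rigorous explanation by matrix inversion was given in \cite{NKK}, where the effect is called \emph{correlation-induced localization}. The role of anisotropy is discussed in \cite{DBK}.

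The mathematical theory has been concerned with summable kernels. After the work \cite{FS} on nearest-neighbour hopping, Aizenman and Molchanov \cite{AM} proved localization at strong disorder if $\sum_x|K(x)|^s<\infty$ for some $s<1$. This covers $\alpha>d$. A multiscale proof for large exponents was given in \cite{Shi}. More recently, Jiang and Shi have studied power-law hopping at strong disorder in a setting which includes $|x|^{-3}$ on $\Z$ and $\Z^2$ \cite{JS2}. They also proved localization at every disorder for $d=1$ and $\alpha>3/2$ \cite{JS1}. For hierarchical hopping, localization is known from \cite{Mol,Kri}. To our knowledge, localization has not been proved for a non-summable translation-invariant kernel on $\Z^d$ with an independent potential. Our purpose is to do so when the $V_x$ have the Cauchy law, that is, in the model of Lloyd \cite{Llo}.

One step of our argument resembles an idea from the work of Steinke \cite{Ste} on the interaction energy of dislocation loops, which builds on \cite{JM,Fir}. There, a lattice sum with a kernel of the critical homogeneity $-d$ is computed by separating long-range from short-range oscillations. On slowly varying functions, the effect of the lattice reduces to multiplication by a constant, which is a lattice sum of the kernel. That constant is finite in \cite{Ste} because the kernel has mean zero on spheres. We make a similar separation at every length $2^n$ for kernels \emph{without} this cancellation. The lattice sum $t_n$ up to the length $2^n$ then diverges like $\eps n$, and this divergence is what localizes the particle.

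To be more precise, we measure the transmission through a shell of radius $2^n$ by a conductance, in the spirit of the scaling theory \cite{AALR}. For the hops shorter than $2^n$, the conductances of successive shells multiply, as in the finite-volume criteria of \cite{ASFH}. The longer hops act only through slowly varying functions, on which the averaged resolvent is of size $(1+t_n^2)^{-1/2}$. They therefore add at most $C\eps/(1+t_n^2)$ to the conductance. This is small for every $n$, which closes an induction over the scales. It is also summable in $n$, which gives pure point spectrum.

The model is introduced in Section~\ref{s:model} and the results are stated in Section~\ref{s:main}. Section~\ref{s:proof} contains the induction and the proof for $\alpha=d$. In Section~\ref{s:dual} we turn to $\alpha<d$. Three more routine proofs are collected in Appendix~\ref{s:app}.

\subsection{Notation}

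\begin{itemize}
\item The dimension $d\ge1$ is arbitrary. We write $|x|$ for the Euclidean norm, $Q_r(x)=\{y\in\Z^d:|y-x|_\infty\le r\}$ and $Q_r=Q_r(0)$.
\item Functions on $\Z^d$, such as the indicator $1_X$, are identified with multiplication operators. Inner products are linear in the second argument, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm.
\item For an operator $F$ we set $\Re F=(F+F^*)/2$ and $\Im F=(F-F^*)/(2i)$. The open lower half-plane is $\mathbb C_-$.
\item Constants $C,c>0$ depend only on $d$ unless stated otherwise.
\item We fix a smooth radial function $\vartheta$ on $\R^d$ which equals $1$ for $|x|\le1/2$ and has compact support in $\{|x|<1\}$.
\end{itemize}

\section{Model}\label{s:model}

\subsection{Definition of the Operator}

Let $t$ be a real, even and integrable function on the torus $\R^d/\Z^d$, with Fourier coefficients $K(x)$. We denote by $T$ the self-adjoint Fourier multiplier with symbol $t$, so that $T$ is convolution with $K$. Every real, even $K\in\ell^2(\Z^d)$ arises in this way. So does $|x|^{-\alpha}$ for $0<\alpha<d$, by Lemma~\ref{l:symbol}. Kernels given by a formula are set to zero at $x=0$.

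Let $(V_x)_{x\in\Z^d}$ be independent with density $1/(\pi(1+v^2))$, and let $\eps>0$. Both $T$ and $V$ may be unbounded, so their sum needs to be defined.

\begin{lemma}\label{l:sa}
Almost surely, $\eps T+V$ is essentially self-adjoint on $D(T)\cap D(V)$. Let $H$ be its closure and $G_H(z)=(H-z)^{-1}$. If the finite sets $\Lambda$ increase to $\Z^d$ and $\Im z>0$, then
\begin{equation}\label{e:approx}
(\eps T+V1_\Lambda-i1_{\Lambda^c}-z)^{-1}\to G_H(z)\quad\text{strongly.}
\end{equation}
\end{lemma}

The proof is in the appendix. The left-hand side of \eqref{e:approx} extends to a bounded holomorphic function of each $V_x\in\mathbb C_-$, so averaging replaces $V_x$ by $-i$. This gives Lloyd's formula $\E\,G_H(z)=(\eps T-z-i)^{-1}$. The averaged spectral measure of $\delta_0$ thus has a bounded positive density. In particular the spectrum of $H$ is almost surely $\R$, and a given energy is almost surely not an eigenvalue.

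We measure spreading by the \emph{escape probability}
\[
\cP(E,\eta,R)=\eta\,\E\sum_{y\notin Q_R}|G_H(y,0;E+i\eta)|^2 .
\]
By Plancherel's identity,
\[
\frac1\pi\int_\R\cP(E,\eta,R)\,dE=2\eta\int_0^\infty e^{-2\eta s}\,\E\|1_{Q_R^c}e^{-isH}\delta_0\|^2\,ds .
\]
Lloyd's formula shows that $\cP\le1$. We use the following criterion from \cite{Gra}, whose proof is recalled in the appendix.

\begin{lemma}\label{l:rage}
Let $I$ be a bounded open interval. If $\cP(E,\eta,R)\to0$ as $R\to\infty$, uniformly in $E\in I$ and $\eta\in(0,1]$, then the spectrum of $H$ in $I$ is almost surely pure point.
\end{lemma}

\subsection{Formula for the Symbol}

For exponents below $d$, we split the symbol into a long-range and a short-range part by Ewald's method.

\begin{lemma}\label{l:symbol}
Let $0<\alpha<d$, $\sigma=d-\alpha$ and $c_\alpha=\pi^{\alpha/2}/\Gamma(\alpha/2)$. The kernel $|x|^{-\alpha}$ has an integrable symbol $t$, which is smooth away from $\Z^d$. On $[-\frac12,\frac12]^d\setminus\{0\}$ we have $t=t_{\rm L}+t_{\rm S}$, where
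\[
t_{\rm L}(k)=c_\alpha\int_0^1s^{-\sigma/2-1}e^{-\pi|k|^2/s}\,ds>0,\qquad |t_{\rm S}|\le C .
\]
Moreover, with constants independent of $\alpha$,
\begin{equation}\label{e:symbol}
c_\alpha|k|^{-\sigma}\le C(1+\sigma t_{\rm L}(k)),\qquad
|k|^{|\beta|}|\partial^\beta t(k)|\le C_\beta(1+\sigma t_{\rm L}(k))\quad\text{for }|\beta|\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
We write $|x|^{-\alpha}=c_\alpha\int_0^\infty s^{\alpha/2-1}e^{-\pi s|x|^2}ds$ and apply Poisson summation for $s<1$. This gives $t_{\rm L}$ and
\[
t_{\rm S}(k)=c_\alpha\sum_{\nu\ne0}\int_0^1s^{-\sigma/2-1}e^{-\pi|k+\nu|^2/s}ds-\frac{2c_\alpha}{\alpha}
+c_\alpha\sum_{x\neq0}e^{-2\pi ik\cdot x}\int_1^\infty s^{\alpha/2-1}e^{-\pi s|x|^2}ds .
\]
The integral of $t_{\rm L}$ over $\R^d$ is $2c_\alpha/\alpha$, which is bounded for $\alpha\in(0,d)$. The function $t_{\rm S}$ and each of its derivatives are bounded on the cube, uniformly in $\alpha$.

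For $|k|\le1$, restricting the integral to $s\ge|k|^2$ yields $\sigma t_{\rm L}\ge2e^{-\pi}c_\alpha(|k|^{-\sigma}-1)$. This proves the first inequality, which is trivial for $|k|>1$. With $u=|k|/\sqrt s$ and $|\beta|\geq 1$, we have $|k|^{|\beta|}|\partial^\beta e^{-\pi|k|^2/s}|\le C_\beta ue^{-u^2}$. Integration in $s$ gives $|k|^{|\beta|}|\partial^\beta t_{\rm L}|\le C_\beta c_\alpha|k|^{-\sigma}$, and the second inequality follows from the first.
\end{proof}

\section{Main Result}\label{s:main}

We first introduce the conductance. Let $A$ be a self-adjoint Fourier multiplier with a real and even symbol. The energy will be included in $A$ as an additive constant.

\begin{definition}\label{d:adm}
A potential $Z=(Z_x)_{x\in\Z^d}$ is \emph{admissible} if the $Z_x\in\mathbb C_-$ are independent, all but finitely many are equal to $-i$, and
\begin{equation}\label{e:mv}
\E\,h(Z_x)\le h(-i)\quad\text{for all $x$ and all harmonic }h\colon\mathbb C_-\to[0,\infty).
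\end{equation}
We set $G=(A+Z)^{-1}$. We write $G^X$ for the same operator with $Z$ replaced by $-i$ on $X$, and say that $X$ has been made \emph{absorbing}. For $r<r'$, the \emph{conductance} of a shell is
\[
\cG_A(r,r')=\|1_YG^{X\cup Y}1_X\|_\HS,\qquad X=Q_r,\quad Y=Q_{r'}^c .
\]
It depends only on the potential in $Q_{r'}\setminus Q_r$. Finally, we let
\[
\fg_A(r)=\sup_{Z\text{ admissible}}\E\min\{1,\cG_A(r,2r)\}.
\]
\end{definition}

We make two assumptions on the kernel of $A$.
\begin{itemize}
\item[(A1)] It has the form $e\delta_0+\sum_{n\ge0}K_n$, where $e\in\R$ and $K_n(x)=2^{-nd}\kappa_n(x/2^n)$. The functions $\kappa_n$ are real, even and compactly supported in $(-1,1)^d$, and $\|\kappa_n\|_{C^{d+3}}\le b_n$.
\item[(A2)] The bounds satisfy $0<2^{-d}b_n\le b_{n+1}\le b_n$ for all $n$.
\end{itemize}
The $b_n$ need not tend to zero, and $A$ may be unbounded. We define the lattice sums $t_n$ and the \emph{screened couplings} $\omega_n$ by
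\begin{equation}\label{e:omega}
t_n=e+\sum_{m\le n}\sum_{x\in\Z^d}K_m(x),\qquad\omega_n=\frac{b_n}{1+t_n^2}.
\end{equation}

\begin{proposition}\label{p:cond}
There is $\delta_0=\delta_0(d)>0$ with the following property. If $A$ satisfies (A1) and (A2) with $b_0\le\delta_0$, then $\fg_A(8^j)\le C\omega_{3j}$ for all $j\ge1$.
\end{proposition}

The proof is completed in Section~\ref{s:sep}. The next proposition, proved in Section~\ref{s:escape}, holds for every symbol $t$ and is uniform in $\eta$.

\begin{proposition}\label{p:escape}
Let $E\in\R$, $\eta\in(0,1]$ and $A=(\eps T-E)/(1+\eta)$. Then for all $R\ge24$,
\[
\cP(E,\eta,R)\le C\sum_{j\ge1,\ 8^j>R/24}\fg_A(8^j).
\]
\end{proposition}

Together they give our main result, which includes $K(x)=|x|^{-3}$ on $\Z^3$.

\begin{theorem}\label{t:crit}
Let $K(x)=\Omega(x/|x|)|x|^{-d}$, where $\Omega$ is smooth, real and even, and $\int_{\mathbb S^{d-1}}\Omega\ne0$. There are $\eps_0,C>0$, depending only on $d$ and $\Omega$, such that for $0<\eps\le\eps_0$ the spectrum of $H$ is almost surely pure point. Moreover,
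\[
\cP(E,\eta,R)\le\frac{C(1+|E|)}{\eps\log R}\qquad\text{for all }E\in\R,\ \eta\in(0,1],\ R\ge2 .
\]
\end{theorem}

Localization persists below the critical exponent. Let $E_\pm=\max\{\pm E,0\}$ and
\[
\varrho(E)=\frac{(2+E_+)^2}{2+E_-}.
\]
This function is increasing and tends to zero as $E\to-\infty$.

\begin{theorem}\label{t:sub}
There are $\eps_0,c_0>0$, depending only on $d$, such that the following holds. Let $K(x)=|x|^{-\alpha}$ with $0<\alpha<d$, and let $0<\eps\le\eps_0$. Then the spectrum of $H$ is almost surely pure point in the half-line
\[
J=\{E\in\R:(d-\alpha+\eps)\varrho(E)<c_0\}.
\]
Moreover, $\cP(E,\eta,R)\le C(d,\alpha,\eps)R^{-(d-\alpha)}$ for all $E\in J$, $\eta\in(0,1]$ and $R\ge1$.
\end{theorem}

The proof is the subject of Section~\ref{s:dual}. For regular kernels of any sign, the two propositions also show that summability is enough, without an exponent $s<1$.

\begin{corollary}\label{c:sum}
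Let $b\colon(0,\infty)\to(0,1]$ be non-increasing, with $b(2r)\ge2^{-d}b(r)$ and $\int_1^\infty b(r)\,dr/r<\infty$. Let $K\in C^{d+3}(\R^d\setminus\{0\})$ be real and even, with
\[
|\partial^\beta K(x)|\le b(|x|)|x|^{-d-|\beta|}\qquad\text{for }|x|\ge1/2,\ |\beta|\le d+3 .
\]
Then for $0<\eps\le\eps_0(d)$ the spectrum of $H$ is almost surely pure point, and $\cP(E,\eta,R)\le C\eps\int_R^\infty b(r)\,dr/r$ for all $E\in\R$, $\eta\in(0,1]$ and $R\ge24$.
\end{corollary}

\begin{remark}
We comment on the assumptions. The Cauchy law enters through \eqref{e:mv} and is essential to our proof. We do not treat uniform or Gaussian disorder. If $\Omega$ has mean zero, as for dipolar couplings, then $t_n$ is bounded and the $\omega_n$ are not summable. This is the case in which \cite{Lev} predicts delocalization. For $\alpha<d$ we make no claim outside $J$, and we prove only upper bounds for $\cP$.
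\end{remark}

\begin{remark}
We compare the results with the literature. Corollary~\ref{c:sum} applies to a multiple of $|x|^{-d}\log^{-p}(2+|x|)$ for $p>1$, which does not satisfy the condition of \cite{AM} for any $s<1$. For the kernel $|x|^{-(2d-\alpha)}$ it gives the same rate $R^{-(d-\alpha)}$ as Theorem~\ref{t:sub}, in agreement with the duality of \cite{DKSS}.

The inversion of \cite{NKK} does not by itself lead to a small hopping term. The symbol $1/(1+\eps t)$ vanishes at the origin and is close to $1$ on most of the torus. The off-diagonal part of its kernel therefore has $\ell^1$-norm at least $1-o(1)$ as $\eps\to0$. Proposition~\ref{p:cond} only needs smallness at each scale separately.
\end{remark}

\section{Absorbers, Conductances and Oscillations}\label{s:proof}

\subsection{Averaging over the Potential}

Let $Z$ be admissible and put $W=-\Im Z$. For each realization, $Z$ is bounded and $W$ is bounded away from zero, so $G$ is a bounded operator. It satisfies
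\[
G(x,y)=G(y,x),\qquad\Im G=G^*WG=GWG^* .
\]
It follows that $S=1+2iW^{1/2}GW^{1/2}$ is unitary. In particular,
\begin{equation}\label{e:contr}
\|1_XG^X1_X\|\le1\quad\text{and}\quad S_X:=1_X(1+2iG^X)1_X\text{ is a contraction on }\ell^2(X).
\end{equation}

We write $\E_X$ for the average over the $Z_x$ with $x\in X$. Applying \eqref{e:mv} to one variable at a time, we see that $\E_X$ of a non-negative pluriharmonic function is at most its value at $Z|_X=-i$. For bounded holomorphic functions, equality holds.

\begin{lemma}\label{l:mono}
Let $X\subseteq\Z^d$.
\begin{itemize}
\item[(i)] For $f\in\ell^2$ we have $\E_X\Im\langle f,Gf\rangle\le\Im\langle f,G^Xf\rangle$. In particular,
\[
\E\|W^{1/2}Gf\|^2=\E\|W^{1/2}G^*f\|^2\le\|(A-i)^{-1}f\|^2 .
\]
\item[(ii)] For $y\notin X$ we have $\E_X\|1_XW^{1/2}G\delta_y\|^2\le\|1_XG^X\delta_y\|^2$.
\item[(iii)] If $X$ and $Y$ are disjoint, then $\E_{X\cup Y}\|1_YW^{1/2}GW^{1/2}1_X\|_\HS^2\le\|1_YG^{X\cup Y}1_X\|_\HS^2$.
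\end{itemize}
\end{lemma}

\begin{proof}
The function $\Im\langle f,Gf\rangle$ is non-negative and pluriharmonic in $Z$, which gives (i). For (ii), unitarity yields
\[
4W_y\|1_XW^{1/2}G\delta_y\|^2=\|1_XS\delta_y\|^2=1-\|1_{X^c}S\delta_y\|^2 .
\]
The vector $1_{X^c}S\delta_y$ is bounded and holomorphic in $Z|_X$, so its mean is its value at $Z|_X=-i$. Jensen's inequality proves (ii). To get (iii), multiply (ii) by $W_y$ and sum over $y\in Y$. Then repeat the argument with $X$ and $Y$ exchanged, using the symmetry of $G$.
\end{proof}

We also need to pass from $G^X$ back to $G$ when $X$ is finite. On $\ell^2(X)$, let
\[
\Delta=Z+i,\qquad\zeta=\frac{Z+i}{Z-i},\qquad\Gamma=1_XG^X1_X .
\]
Then $\|\zeta\|<1$ and $\Delta=-2i\zeta(1-\zeta)^{-1}$. Consequently,
\[
1+\Gamma\Delta=(1-S_X\zeta)(1-\zeta)^{-1},\qquad1+\Delta\Gamma=(1-\zeta)^{-1}(1-\zeta S_X).
\]
The resolvent identity now gives
\begin{align}
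G&=G^X+2i\,G^X1_X\,\zeta(1-S_X\zeta)^{-1}\,1_XG^X,\label{e:open1}\\
G1_X&=G^X1_X\,(1-\zeta S_X)^{-1}(1-\zeta).\label{e:open2}
\end{align}
The inverses in these formulas are controlled by the next lemma. It is a form of Kolmogorov's weak-type inequality, and is analogous to the Hilbert--Schmidt bound of \cite{AENSS}.

\begin{lemma}\label{l:weak}
Let $X$ be finite. Let $\cC$ be a contraction on a finite-dimensional space which depends holomorphically on $Z|_X$. Assume that $1-\cC$ is invertible, and that $\cC^2=0$ at $Z|_X=-i$. If $P$ and $Q$ are bounded operators which do not depend on $Z|_X$, then $N=P(1-\cC)^{-1}Q$ satisfies
\[
\E_X\|N\|_\HS^{1/2}\le C\|P\|_\HS^{1/2}\|Q\|_\HS^{1/2},\qquad
\E_X\min\{a,\|N\|_\HS^2\}\le C\sqrt a\,\|P\|_\HS\|Q\|_\HS\quad(a>0).
\]
\end{lemma}

\begin{proof}
Let $F=(1-\cC)^{-1}$. Since $\cC$ is a contraction, $\Re F\ge1/2$. At $Z|_X=-i$ we have $F=1+\cC$, so $\|F\|\le2$ there.

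For $v\ne0$ and $s>0$, put $w=\langle v,Fv\rangle$. The function $\Re(w/(w+s))$ is non-negative and pluriharmonic. It is at least $1/4$ if $|w|\ge s$, and at most $2\|v\|^2/s$ at $Z|_X=-i$. Hence $\Prob_X(|w|\ge s)\le8\|v\|^2/s$. Polarization gives
\[
\Prob_X(|\langle u,Fv\rangle|\ge s)\le C\|u\|\|v\|/s\qquad\text{for all }u,v .
\]
Let $g$ and $h$ be independent standard complex Gaussian vectors in the finite-dimensional ranges of $P$ and $Q^*$. For fixed $N$, the variable $|\langle g,Nh\rangle|$ has second moment $\|N\|_\HS^2$ and fourth moment at most $4\|N\|_\HS^4$. By the Paley--Zygmund inequality, it is at least $\|N\|_\HS/2$ with probability at least $1/8$. Therefore
\[
\Prob_X(\|N\|_\HS\ge s)\le\frac Cs\,\E\big[\|P^*g\|\,\|Qh\|\big]\le\frac Cs\|P\|_\HS\|Q\|_\HS .
\]
Both claims follow by integrating in $s$.
\end{proof}

\subsection{The Short-Range Part}

Until the end of Section~\ref{s:sep}, we assume (A1), (A2) and $b_0\le2^{-d-1}$. We identify $K_m$ with the corresponding convolution operator and note that
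\begin{equation}\label{e:Km}
\|K_m\|_{\ell^1}\le2^db_m,\qquad\|K_m\|_{\ell^2}\le C2^{-md/2}b_m .
\end{equation}
Given $n\ge0$, we set $\ell=2^n$ and split
\[
A=A_n+B_n,\qquad A_n=e+\sum_{m\le n}K_m .
\]
The operator $A_n$ has range less than $\ell$. Its norm may be large, but its commutators with slowly varying functions are not. Let $\chi_{a,\ell}$ be equal to $1$ for $|x|_\infty\le a\ell$, equal to $0$ for $|x|_\infty\ge(a+1)\ell$, and affine in $|x|_\infty$ in between. By Schur's test,
\begin{equation}\label{e:comm}
\|[A_n,\chi_{a,\ell}]\|\le\sum_{m\le n}2^{m-n}\|K_m\|_{\ell^1}\le1 .
\end{equation}
The kernel of this commutator vanishes unless both arguments lie in $Q_{(a+2)\ell}\setminus Q_{(a-1)\ell}$. We define
\[
\varphi_n=\sup_Z\E\,\cG_A(\ell,2\ell)^{1/2},\qquad\varphi_n'=\sup_Z\E\,\cG_{A_n}(\ell,2\ell)^{1/2},
\]
where the suprema are over admissible potentials.

\begin{lemma}\label{l:series}
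For every admissible potential, $\E\,\cG_{A_n}(8\ell,16\ell)^{1/2}\le C(\varphi_n')^2$.
\end{lemma}

\begin{proof}
All resolvents in this proof are formed with $A_n$. Let
\[
g_1=\cG_{A_n}(8\ell,10\ell),\qquad g_2=\cG_{A_n}(14\ell,16\ell).
\]
These variables are independent. We first claim that
\begin{equation}\label{e:cover}
\E g_1^{1/2}\le C\varphi_n',\qquad\E g_2^{1/2}\le C\varphi_n' .
\end{equation}
For $r\in\{8\ell,14\ell\}$, partition $Q_r$ into at most $C$ sets $X_k\subseteq Q_\ell(x_k)$ with $x_k\in Q_r$. The set $Y'=Q_{r+2\ell}^c$ lies outside each $Q_{2\ell}(x_k)$. The potential which is absorbing on $Q_r\cup Y'$ is admissible. We apply Lemma~\ref{l:mono}(iii) to it, with the sets $Q_\ell(x_k)$ and $Q_{2\ell}(x_k)^c$. By Jensen's inequality and translation invariance,
\[
\E\|1_{Y'}G^{Q_r\cup Y'}1_{X_k}\|_\HS^{1/2}\le\varphi_n' .
\]
Summing over $k$ proves \eqref{e:cover}.

Now let $X=Q_{8\ell}$, $B=Q_{14\ell}\setminus Q_{10\ell}$ and $Y=Q_{16\ell}^c$. We set
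\[
G_0=G^{X\cup B\cup Y},\qquad G_1=G^{X\cup Q_{10\ell}^c},\qquad G_2=G^{Q_{14\ell}\cup Y}.
\]
Let $\chi=\chi_{11,\ell}$ and $D=[A_n,\chi]$, so that $D=1_BD1_B$ and $\|D\|\le1$. The potentials of $G_0$ and $G_1$ agree on the support of $\chi$. Those of $G_0$ and $G_2$ agree on the support of $1-\chi$. Hence
\[
G_01_X=\chi G_11_X-G_0DG_11_X,\qquad G_01_Y=(1-\chi)G_21_Y+G_0DG_21_Y .
\]
We have $\|1_BG_01_B\|\le1$ by \eqref{e:contr}. Using also the symmetry of the resolvents, we deduce
\begin{equation}\label{e:three}
\|1_BG_01_X\|_\HS\le2g_1,\qquad\|1_YG_01_B\|_\HS\le2g_2,\qquad\|1_YG_01_X\|_\HS\le2g_1g_2 .
\end{equation}

It remains to restore the random potential on $B$. By \eqref{e:open1},
\[
1_YG^{X\cup Y}1_X=1_YG_01_X+2i\,(1_YG_01_B)\,\zeta(1-S_B\zeta)^{-1}\,(1_BG_01_X),
\]
where $S_B=1_B(1+2iG_0)1_B$. The middle factor is the upper right block of $(1-\cC)^{-1}$ for
\[
\cC=\begin{pmatrix}0&\zeta\\S_B&0\end{pmatrix}.
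\]
This matrix satisfies the assumptions of Lemma~\ref{l:weak}. Together with \eqref{e:three}, we obtain
\[
\E_B\,\cG_{A_n}(8\ell,16\ell)^{1/2}\le C(g_1g_2)^{1/2}.
\]
Independence and \eqref{e:cover} finish the proof.
\end{proof}

\subsection{The Long-Range Part}

On functions with only long-range oscillations, $A_n$ acts essentially as the number $t_n$. The next lemma turns this into a bound for the averaged resolvent.

\begin{lemma}\label{l:screen}
Let $j\ge n$ and $L\ge1$. Let $f$ be supported in $Q_{20\cdot2^j}$, with $|f|\le1$ and Lipschitz constant at most $L2^{-j}$. Then for $\bar A\in\{A,A_n\}$,
\[
\|(\bar A-i)^{-1}f\|\le\frac{C(L+j-n)\,2^{jd/2}}{(1+t_n^2)^{1/2}} .
\]
\end{lemma}

\begin{proof}
We have
\[
(A_n-t_n)f=\sum_{m\le n}\sum_xK_m(x)\big(f(\cdot-x)-f\big).
\]
This function is supported in $Q_{21\cdot2^j}$ and bounded by $CL$, so its norm is at most $CL2^{jd/2}$. By \eqref{e:Km} and Young's inequality,
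\[
\|K_mf\|\le C2^{jd/2}\min\{1,2^{(j-m)d/2}\}.
\]
Summing over $m>n$ gives $\|B_nf\|\le C(1+j-n)2^{jd/2}$. In both cases we thus have $\|(\bar A-t_n)f\|\le C(L+j-n)2^{jd/2}$. The claim follows from
\[
(t_n-i)(\bar A-i)^{-1}f=f-(\bar A-i)^{-1}(\bar A-t_n)f .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:compare}
Let $r\in\{\ell,8\ell\}$ and let $Z$ be admissible. There is a random variable $\xi\ge0$ with $\E\xi\le C\omega_n$ such that
\[
\cG_A(r,2r)\le2\cG_{A_n}(r,2r)+\xi,\qquad\cG_{A_n}(r,2r)\le2\cG_A(r,2r)+\xi .
\]
\end{lemma}

\begin{proof}
Let $X=Q_r$ and $Y=Q_{2r}^c$. We may assume that $Z=-i$ on $X\cup Y$. Put $G=(A+Z)^{-1}$, $G'=(A_n+Z)^{-1}$, $\chi=\chi_{17,\ell}$ and $D=[A_n,\chi]$. Then $D=1_YD1_Y$ and $\|D\|\le1$. Since finitely supported vectors belong to $D(A)$, we have
\begin{align*}
G1_X&=\chi G'1_X-G(D+B_n\chi)G'1_X,\\
G'1_X&=\chi G1_X-G'(D-\chi B_n)G1_X .
\end{align*}
In view of \eqref{e:contr}, both inequalities hold with
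\[
\xi=\|1_YGB_n\chi G'1_X\|_\HS+\|1_YG'\chi B_nG1_X\|_\HS .
\]

To estimate $\xi$, we write $B_n\chi$ as a superposition of rank-one operators. For $m>n$ and $k\in\R^d$, let
\[
f_{m,k}(x)=\chi_{19,2^m}(x)\,e^{2\pi ik\cdot x/2^m},\qquad h_{m,k}(x)=\chi(x)\,e^{2\pi ik\cdot x/2^m}.
\]
We have $K_m\chi=\chi_{19,2^m}K_m\chi$. Fourier inversion for $\kappa_m$ therefore gives
\[
B_n\chi=\sum_{m>n}2^{-md}\int_{\R^d}\hat\kappa_m(k)\,f_{m,k}\langle h_{m,k},\cdot\,\rangle\,dk,\qquad
|\hat\kappa_m(k)|\le Cb_n(1+|k|)^{-d-3}.
\]
Recall that $W=1$ on $X\cup Y$. By the Cauchy--Schwarz inequality and Lemma~\ref{l:mono}(i),
\[
\E\big[\|1_YGf_{m,k}\|\,\|1_XG'^*h_{m,k}\|\big]\le\|(A-i)^{-1}f_{m,k}\|\,\|(A_n-i)^{-1}h_{m,k}\| .
\]
Lemma~\ref{l:screen} applies with $L=C(1+|k|)$, taking $j=m$ for $f_{m,k}$ and $j=n$ for $h_{m,k}$. Hence
\[
\E\|1_YGB_n\chi G'1_X\|_\HS\le\frac{Cb_n}{1+t_n^2}\sum_{m>n}(1+m-n)2^{(n-m)d/2}\int_{\R^d}\frac{dk}{(1+|k|)^{d+1}}\le C\omega_n .
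\]
The second term of $\xi$ is estimated in the same way, since $\chi B_n$ is the adjoint of $B_n\chi$.
\end{proof}

\subsection{Scale Separation}\label{s:sep}

\begin{proof}[Proof of Proposition~\ref{p:cond}]
By \eqref{e:Km} we have $|t_{n+1}-t_n|\le1$. Together with (A2), this shows that $\omega_n\le C_2\omega_{n+3}$ for a constant $C_2=C_2(d)\ge1$. We also have $\omega_n\le b_0\le1$.

Lemma~\ref{l:compare} with $r=\ell$ gives
\begin{equation}\label{e:phiprime}
\varphi_n'\le2\varphi_n+C\omega_n^{1/2}.
\end{equation}
Lemma~\ref{l:compare} with $r=8\ell$ and Lemma~\ref{l:series} give $\varphi_{n+3}\le C(\varphi_n')^2+C\omega_n^{1/2}$. The operator $A_0$ is a multiple of the identity, so $\cG_{A_0}=0$, and Lemma~\ref{l:compare} also bounds $\varphi_0$. Altogether there is $C_1=C_1(d)$ such that
\[
\varphi_0\le C_1\omega_0^{1/2},\qquad\varphi_{n+3}\le C_1\big(\varphi_n^2+\omega_n^{1/2}\big).
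\]
Let $M=2C_1C_2^{1/2}$ and $\delta_0=\min\{2^{-d-1},M^{-4}\}$. If $\varphi_n\le M\omega_n^{1/2}$, then $\varphi_n^2\le\omega_n^{1/2}$, and hence
\[
\varphi_{n+3}\le2C_1\omega_n^{1/2}\le M\omega_{n+3}^{1/2}.
\]
By induction, $\varphi_n\le M\omega_n^{1/2}$ whenever $n$ is a multiple of $3$. For these $n$, \eqref{e:phiprime} yields $(\varphi'_n)^2\le C\omega_n$.

To remove the square root, we use the two lemmas once more. Since $\min\{1,a\}\le\sqrt a$,
\[
\E\min\{1,\cG_A(8\ell,16\ell)\}\le\E\big(2\cG_{A_n}(8\ell,16\ell)\big)^{1/2}+\E\xi\le C(\varphi_n')^2+C\omega_n\le C\omega_{n+3}.
\]
This is the claim for $8^j=8\ell$.
\end{proof}

\subsection{Escape Probability}\label{s:escape}

\begin{proof}[Proof of Proposition~\ref{p:escape}]
Let $r=8^j$ and
\[
X=Q_r,\qquad Y=Q_{2r}^c,\qquad Y_0=Q_{25r}\setminus Q_{2r}.
\]
For a finite set $\Lambda\supseteq Q_{25r}$, let $Z_x=(V_x-i\eta)/(1+\eta)$ on $\Lambda$ and $Z_x=-i$ elsewhere. For $x\in\Lambda$, the law of $Z_x$ is the harmonic measure of a horizontal line in $\mathbb C_-$ seen from $-i$. Hence $Z$ is admissible. We have $W=w:=\eta/(1+\eta)$ on $\Lambda$. The left-hand side of \eqref{e:approx} at $z=E+i\eta$ is $G/(1+\eta)$.

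We bound $\Phi=w\|1_{Y_0}G1_X\|_\HS^2$ in two ways. Since $W=w$ on $Y_0$, Lemma~\ref{l:mono}(ii) gives
\[
\E_Y\Phi\le\|1_YG^Y1_X\|_\HS^2 .
\]
Since $W=w$ on $X$ and $G$ is symmetric, Lemma~\ref{l:mono}(i) and \eqref{e:contr} give
\[
\E_Y\Phi\le\sum_{y\in Y_0}\E_Y\Im G(y,y)\le\sum_{y\in Y_0}\Im G^Y(y,y)\le|Y_0| .
\]
Next we apply \eqref{e:open2} to the potential which is absorbing on $Y$. As $\|1-\zeta\|\le2$, it shows that
\[
\|1_YG^Y1_X\|_\HS\le2\|1_YG^{X\cup Y}1_X(1-\zeta S_X)^{-1}\|_\HS,
\]
where $S_X=1_X(1+2iG^{X\cup Y})1_X$. We use Lemma~\ref{l:weak} with $\cC=\zeta S_X$, $P=2\cdot1_YG^{X\cup Y}1_X$, $Q=1_X$ and $a=|Y_0|$. The result is
\[
\E_{X\cup Y}\Phi\le\min\big\{|Y_0|,\ C|X|^{1/2}|Y_0|^{1/2}\cG_A(r,2r)\big\}\le Cr^d\min\{1,\cG_A(r,2r)\}.
\]
Thus $\E\Phi\le Cr^d\fg_A(r)$. Letting $\Lambda$ increase to $\Z^d$, we obtain from \eqref{e:approx} and Fatou's lemma that
\[
\eta\,\E\sum_{x\in X}\sum_{y\in Y_0}|G_H(y,x;E+i\eta)|^2\le Cr^d\fg_A(r).
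\]
For each $x\in X$, the set $Y_0$ contains $x+(Q_{24r}\setminus Q_{3r})$. By stationarity,
\[
\eta\,\E\sum_{y\in Q_{24r}\setminus Q_{3r}}|G_H(y,0;E+i\eta)|^2\le C\fg_A(r).
\]
The sets $Q_{24r}\setminus Q_{3r}$ with $r=8^j>R/24$ and $j\geq 1$ cover $Q_R^c$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:crit}]
In this proof constants may depend on $\Omega$. Let $\kappa(x)=K(x)(\vartheta(x)-\vartheta(2x))$. On $\Z^d$ we have $K(x)=\sum_{m\ge1}2^{-md}\kappa(x/2^m)$. Hence $A=(\eps T-E)/(1+\eta)$ satisfies (A1) and (A2) with
\[
e=-\frac E{1+\eta},\qquad\kappa_0=0,\qquad\kappa_m=\frac{\eps\kappa}{1+\eta}\quad(m\ge1),\qquad b_n=C\eps .
\]
We choose $\eps_0\le1$ so that $b_0\le\delta_0$. In polar coordinates, $\int\kappa=\log2\int_{\mathbb S^{d-1}}\Omega\ne0$. The Riemann sums of $\kappa$ with mesh $2^{-m}$ differ from this integral by at most $C2^{-m}$. Therefore
\[
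\Big|(1+\eta)t_n-\Big(\eps n\int\kappa-E\Big)\Big|\le C\eps .
\]
Assume that $\eps\log R\ge C'(1+|E|)$ with $C'$ large. Then every $n$ with $2^n>R/24$ satisfies $n\ge c\log R$ and $|t_n|\ge c\eps n$. Propositions~\ref{p:cond} and~\ref{p:escape} yield
\[
\cP(E,\eta,R)\le C\sum_{n\ge c\log R}\frac{\eps}{\eps^2n^2}\le\frac C{\eps\log R}.
\]
For the remaining $R$, the claimed bound follows from $\cP\le1$. Lemma~\ref{l:rage} now applies to every bounded interval.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:sum}]
We use the same decomposition, now with
\[
\kappa_m(x)=\frac{\eps}{1+\eta}\,2^{md}K(2^mx)(\vartheta(x)-\vartheta(2x)).
\]
Assumptions (A1) and (A2) hold with $b_n=C\eps b(2^n)$. Since $\omega_n\le b_n$, the two propositions give
\[
\cP(E,\eta,R)\le C\eps\sum_{2^n>R/24}b(2^n)\le C\eps\int_R^\infty b(r)\,\frac{dr}r .
\]
We conclude by Lemma~\ref{l:rage}.
\end{proof}

\section{Duality}\label{s:dual}

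For $\alpha<d$, the pieces $\kappa_n$ of $|x|^{-\alpha}$ grow with $n$, and (A2) fails. We therefore first invert the hopping, following \cite{NKK}.

\subsection{Inversion}

\begin{lemma}\label{l:invert}
Let $q\in\R$ and assume that $A-q$ has a bounded inverse. Put
\[
\tilde A=-q-(1+q^2)(A-q)^{-1}.
\]
Then $\fg_A(r)\le\fg_{\tilde A}(r)$ for all $r$.
\end{lemma}

\begin{proof}
The map $z\mapsto q-(1+q^2)/(z+q)$ is a conformal automorphism of $\mathbb C_-$ which fixes $-i$. It sends an admissible potential $Z$ to an admissible potential $\tilde Z$, and it preserves absorbing sites. We have
\[
\tilde A+\tilde Z=-(1+q^2)\big((A-q)^{-1}+(Z+q)^{-1}\big).
\]
Writing $A+Z=(A-q)+(Z+q)$, we deduce that
\[
(A+Z)^{-1}=(Z+q)^{-1}+(1+q^2)(Z+q)^{-1}(\tilde A+\tilde Z)^{-1}(Z+q)^{-1}.
\]
At an absorbing site, $|Z_x+q|^2=1+q^2$. The matrix elements of the two resolvents between distinct absorbing sites therefore have the same modulus. Hence the conductance of any shell is the same for $(A,Z)$ and for $(\tilde A,\tilde Z)$.
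\end{proof}

\subsection{Subcritical Exponents}

\begin{proof}[Proof of Theorem~\ref{t:sub}]
Let $\sigma=d-\alpha$, $\eps'=\eps/(1+\eta)$ and $E'=E/(1+\eta)$, so that $A=\eps'T-E'$. We set
\[
c_*=\max\{1,-E'\},\qquad q=-E'-c_* .
\]
Then $A-q$ has the symbol $u=\eps't+c_*$. If $E'\le-1$ we have $q=0$, and otherwise we have $c_*=1$. In both cases
\[
(1+q^2)/c_*\le C\varrho(E).
\]

We choose $\eps_0\le1$ such that $\eps_0|t_{\rm S}|\le1/2$ in Lemma~\ref{l:symbol}. Then $u\ge c_*/2+\eps't_{\rm L}$, so $A-q$ has a bounded inverse. From \eqref{e:symbol} we obtain, for $1\le|\beta|\le3d+4$,
\[
|k|^{|\beta|}|\partial^\beta u|\le C(\eps+\sigma)u,\qquad\frac1u\le\min\Big\{\frac2{c_*},\ C(d,\alpha,\eps)|k|^\sigma\Big\}.
\]
Since $\eps+\sigma\le1+d$, the chain rule gives $|k|^{|\beta|}|\partial^\beta(1/u)|\le C(\eps+\sigma)/u$. For $E\in J$, the number $q$ is bounded in terms of $d$, $\alpha$ and $\eps$. The symbol $\tilde a=-q-(1+q^2)/u$ of $\tilde A$ therefore satisfies
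\[
|k|^{|\beta|}|\partial^\beta\tilde a(k)|\le\min\{\delta,\delta'|k|^\sigma\},\qquad\delta=C(\eps+\sigma)\varrho(E),\quad\delta'=C(d,\alpha,\eps).
\]

By Lemma~\ref{l:decomp}, $\tilde A$ satisfies (A1) and (A2) with $b_n=C\min\{\delta,\delta'2^{-n\sigma}\}$. On $J$ we have $b_0\le Cc_0$, and we choose $c_0$ so that this is at most $\delta_0$. Lemma~\ref{l:invert} and Proposition~\ref{p:cond} give
\[
\fg_A(8^j)\le\fg_{\tilde A}(8^j)\le C\delta'8^{-j\sigma}.
\]
Proposition~\ref{p:escape} yields the bound on $\cP$ for $R\ge24$, and for smaller $R$ it follows from $\cP\le1$. Finally, we apply Lemma~\ref{l:rage} to bounded open subintervals of $J$.
\end{proof}

\appendix
\section{Appendix}\label{s:app}

The first proof is the classical argument of Murray and von Neumann \cite{MvN} for sums of unbounded operators in a finite von Neumann algebra.

\begin{proof}[Proof of Lemma~\ref{l:sa}]
We consider uniformly bounded random operators $B$ which are covariant under lattice translations, and set $\tau(B)=\E\langle\delta_0,B\delta_0\rangle$. By stationarity, $\tau(B^*B)=\tau(BB^*)$, so $\tau$ is a trace. A covariant projection with trace $1$ is almost surely the identity. For covariant projections we have the usual inequality $\tau(P\wedge P')\ge\tau(P)+\tau(P')-1$.

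Let $P_n=1_{[-n,n]}(T)\wedge1_{[-n,n]}(V)$. These projections increase and $\tau(P_n)\to1$. Their ranges lie in $D(T)\cap D(V)$, which is thus almost surely dense. The operator $B_n^\pm=(\eps T+V\pm i)P_n$ is bounded and covariant, and $\|B_n^\pm f\|\ge\|P_nf\|$. By the polar decomposition, the projection onto its range has trace $\tau(P_n)$. These ranges increase with $n$, so their union is almost surely dense. This proves essential self-adjointness.

For $f\in D(T)\cap D(V)$ we have $(\eps T+V1_\Lambda-i1_{\Lambda^c})f\to Hf$. Hence \eqref{e:approx} holds on the dense set of vectors $(H-z)f$. It holds everywhere because all the resolvents have norm at most $1/\Im z$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:rage}]
Almost surely, the endpoints of $I$ are not eigenvalues. Let $\mu$ be the spectral measure of $\delta_0$, with continuous part $\mu_{\rm c}$, and let $\Pi_\lambda$ be the eigenprojections of $H$. As $\eta\to0$,
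\[
\frac\eta\pi\int_I\|G_H(E+i\eta)\delta_0\|^2dE\to\mu(I),\qquad
\frac\eta\pi\int_I|G_H(y,0;E+i\eta)|^2dE\to\sum_{\lambda\in I}|\langle\delta_y,\Pi_\lambda\delta_0\rangle|^2 .
\]
The first limit is Stone's formula, and the second is Wiener's theorem. We sum the second over $y\in Q_R$ and subtract it from the first. The resulting limit is at least $\mu(I)-\sum_{\lambda\in I}\|\Pi_\lambda\delta_0\|^2=\mu_{\rm c}(I)$. By Fatou's lemma,
\[
\E\,\mu_{\rm c}(I)\le\liminf_{\eta\to0}\frac1\pi\int_I\cP(E,\eta,R)\,dE .
\]
Letting $R\to\infty$ shows that $\mu_{\rm c}(I)=0$ almost surely. By stationarity, the same is true for every $\delta_x$.
\end{proof}

\begin{lemma}\label{l:decomp}
Let $0<\sigma\le d$, $\delta,\delta'>0$ and $b(r)=\min\{\delta,\delta'r^\sigma\}$. Let $a$ be a bounded, real and even function on $\R^d/\Z^d$ which is smooth away from $0$. Assume that
\[
|k|^{|\beta|}|\partial^\beta a(k)|\le b(|k|)\qquad\text{for }k\in[-\tfrac12,\tfrac12]^d\setminus\{0\},\quad1\le|\beta|\le3d+4 .
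\]
Then the multiplier with symbol $a$ satisfies (A1) and (A2) with $b_n=Cb(2^{-n})$.
\end{lemma}

\begin{proof}
Let $\phi_j(k)=\vartheta(2^{j+2}k)$, $c_j=a(2^{-j-2}e_1)$ and $a_j=(1-\phi_j)a+\phi_jc_j$, where $e_1$ is the first unit vector. Then $a_j\to a$ in $L^2$, and for $j\ge1$,
\[
a_j-a_{j-1}=(\phi_{j-1}-\phi_j)(a-c_j)+\phi_{j-1}(c_j-c_{j-1}).
\]
On the annulus $2^{-j-3}\le|k|\le2^{-j-1}$ we have $|a-c_j|\le Cb(2^{-j})$ by the gradient bound. If $d=1$, we also use here that $a$ is even. Hence $a_j-a_{j-1}=f_j(2^jk)$, where $f_j$ is supported in a fixed ball and
\[
\|f_j\|_{C^{3d+4}}\le Cb(2^{-j}).
\]
Similarly, $a_0-c_0$ is the periodization of a function $f_0$ with the same properties. To obtain $f_0$, multiply by an even, smooth and compactly supported function whose integer translates sum to one.

Let $F_j$ be the inverse Fourier transform of $f_j$. It is real and even, and
\[
|\partial^\beta F_j(x)|\le Cb(2^{-j})(1+|x|)^{-3d-4}\qquad\text{for }|\beta|\le d+3 .
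\]
The kernel of $a$ is $c_0\delta_0+\sum_{j\ge0}2^{-jd}F_j(x/2^j)$. Put $\psi_0=\vartheta$ and $\psi_m(x)=\vartheta(x/2^m)-\vartheta(x/2^{m-1})$ for $m\ge1$. Inserting this partition of unity, we obtain the form required in (A1) with $e=c_0$ and
\[
\kappa_n(x)=\sum_{m=0}^n2^{md}(F_{n-m}\psi_m)(2^mx).
\]
Since $b(2^{m-n})\le2^{md}b(2^{-n})$, we conclude that
\[
\|\kappa_n\|_{C^{d+3}}\le C\sum_{m=0}^n2^{m(2d+3)}\,2^{-m(3d+4)}\,b(2^{m-n})\le Cb(2^{-n}).
\]
Assumption (A2) holds because $\sigma\le d$.
\end{proof}

\end{document}
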